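\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\head}[1]{\medskip\noindent{\it #1:}}

\begin{document}
\title{Polynomial automorphisms of $\mathbb{C}^2$ with the same Julia set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If two polynomial automorphisms $H$ and $F$ of $\C^2$ with positive entropy have the same Julia set, or merely have equilibrium measures which are not mutually singular, then
\[
H^n=F^m
\]
for some non-zero integers $n$ and $m$.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial in one variable can almost be recovered from its Julia set. The Julia set determines the Green's function, and the Green's function determines the B\"ottcher function up to a rotation. It follows that if two polynomials have the same Julia set, other than a circle or a segment, then suitable iterates of them agree up to a symmetry of this set (see \cite{Be}).

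In $\C^2$ the corresponding maps are the polynomial automorphisms with positive entropy, which are called {\it loxodromic}. By Friedland--Milnor \cite{FM}, these are the polynomial conjugates of the compositions of H\'enon maps
\begin{equation}\label{normal}
H=H_k\circ\cdots\circ H_1,\qquad H_j(x,y)=(y,p_j(y)-\delta_jx),
\end{equation}
where $\delta_j\neq0$ and $p_j$ is a monic polynomial of degree $d_j\geq2$. Their basic theory is due to Bedford--Smillie (\cite{BS1}, \cite{BS3}), Bedford--Lyubich--Smillie (\cite{BLS}), Forn\ae ss--Sibony (\cite{FS}) and Hubbard--Oberste-Vorth (\cite{HO}).

For a loxodromic automorphism $H$, let $K_H^+$ and $K_H^-$ be the sets of points with bounded forward and backward orbits. The complement of $K_H^+$ is the {\it escaping set}. Put $J_H^\pm=\partial K_H^\pm$. The compact sets
\[
K_H=K_H^+\cap K_H^-\quad\text{and}\quad J_H=J_H^+\cap J_H^-
\]
are the {\it filled Julia set} and the {\it Julia set}. There is a unique measure of maximal entropy $\mu_H$, the {\it equilibrium measure}, and its support $J_H^*$ lies in $J_H$. None of $K_H$, $J_H$, $J_H^*$, $\mu_H$ changes when $H$ is replaced by $H^n$ with $n\neq0$. This article is about the converse. {\it Must two loxodromic automorphisms with the same Julia set have a common iterate?}

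Lamy \cite{La} proved this for the unbounded set $J^+$ in place of $J$, and Vigny \cite{Vi} extended his theorem to higher dimensions. Bera--Pal--Verma \cite{BPV} and Bera--Verma \cite{BV} described the holomorphic automorphisms of $\C^2$ which preserve escaping sets. For the compact set $J$, the answer is yes if $H$ and $F$ have the form (\ref{normal}) in the {\it same} coordinates (Lamy, Dujardin--Favre; see \cite{DF} and \cite{Du}). The reason is that the Green's functions of both maps can then be read off from the pluricomplex Green's function of $J$. In general there are no such coordinates, and the argument breaks down.

The closest earlier work on the general case is that of Dujardin \cite{Du}. Using measure rigidity for random dynamical systems, he shows that the stronger hypothesis $\mu_H=\mu_F$ gives a common iterate, provided that one of the Jacobians has modulus different from $1$ or that the Julia set is disconnected. He conjectures that this proviso is unnecessary. He also records that the problem for $J_H=J_F$ is open apart from special cases, such as that of hyperbolic maps. We prove the conjecture and solve this problem in full (Theorem \ref{main2}).

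Our use of the B\"ottcher function is related to the work of Pal \cite{Pal} on H\'enon maps with biholomorphic escaping sets, which builds on \cite{Bo}, \cite{BRT} and \cite{HO}. There, a biholomorphism is shown to act on the B\"ottcher coordinate by a rotation. Since the dynamics raises this coordinate to the $d$-th power, only finitely many rotations can occur, and the expansion of the B\"ottcher function at infinity turns the analytic relation into an identity between polynomials. We adapt this argument in the proof of Lemma \ref{group}. We also use the expansion on an entire curve contained in $K^-$, and find that the trace of the escaping set on such a curve admits no small translations (Proposition \ref{discrete}). This is exactly what is needed to recognize the stable and unstable directions in a magnified picture of the equilibrium measure. It leads to the following result.

\begin{thm}\label{main}
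Let $H$ and $F$ be loxodromic automorphisms of $\C^2$. Let $\sigma$ be a holomorphic automorphism of $\C^2$ such that $\sigma_*\mu_H$ and $\mu_F$ are not mutually singular. Then $\sigma$ is a polynomial automorphism and
\[
\sigma\circ H^n\circ\sigma^{-1}=F^m
\]
for some non-zero integers $n$ and $m$.
\end{thm}

Nothing is assumed here about the Jacobians, the degrees or hyperbolicity. Now the filled Julia set determines the null sets of the equilibrium measure. As noted in \cite{Du}, this follows from a theorem of Levenberg \cite{Le}; we prove a local version in Lemma \ref{class}. Taking $\sigma$ to be the identity, we obtain the answer to the question above.

\begin{thm}\label{main2}
For loxodromic automorphisms $H$ and $F$ of $\C^2$, the following are equivalent:
\begin{itemize}
\item[(a)] $J_H=J_F$;
\item[(b)] $J_H^*=J_F^*$;
\item[(c)] $K_H=K_F$;
\item[(d)] $\mu_H=\mu_F$;
\item[(e)] $K_H\cap O=K_F\cap O$ for some open set $O$ which meets $J_H^*$;
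\item[(f)] $\mu_H$ and $\mu_F$ are not mutually singular;
\item[(g)] $H^n=F^m$ for some non-zero integers $n$ and $m$.
\end{itemize}
\end{thm}

Cantat--Dujardin \cite{CD1} proved that a holomorphic conjugacy between loxodromic automorphisms is polynomial. Theorem \ref{main} shows that it is enough for the map to match the Julia sets.

\begin{cor}\label{cor}
A holomorphic automorphism of $\C^2$ which maps $J_H$ onto $J_F$ is polynomial, and it conjugates a non-trivial iterate of $H$ to one of $F$. The iterates of $H$ have finite index in the group of all holomorphic automorphisms of $\C^2$ which preserve $J_H$.
\end{cor}

\section{Preliminaries}

In this section $H$ has the form (\ref{normal}), $d=d_1\cdots d_k$, and we drop the subscript $H$. The inverse $H^{-1}$ is conjugate to a map of the form (\ref{normal}) by an affine map which exchanges the points $[1:0:0]$ and $[0:1:0]$ at infinity. So every statement about $H$ has a counterpart for $H^{-1}$.

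\head{Green's functions} The functions
\[
G^\pm=\lim_{n\to\infty}d^{-n}\log^+\|H^{\pm n}\|
\]
are continuous, non-negative and plurisubharmonic. They vanish exactly on $K^\pm$, are pluriharmonic elsewhere, and satisfy $G^\pm\circ H=d^{\pm1}G^\pm$. Further,
\begin{equation}\label{growth}
G:=\max\{G^+,G^-\}=\log^+\|\cdot\|+O(1).
\end{equation}
The set $K^+$ accumulates at infinity exactly at $[1:0:0]$, and $K^-$ exactly at $[0:1:0]$ (see \cite{BS1}, \cite{FS}). We shall use the following theorem of Forn\ae ss--Sibony \cite{FS2}.
\begin{itemize}
\item[(U)] Every positive closed $(1,1)$-current in $\C^2$ supported in $K^\pm$ is a multiple of $dd^cG^\pm$.
\end{itemize}
No assumption on the mass is needed: such a current extends to $\mathbb{P}^2$, since its support has only one point at infinity.

\head{Equilibrium measure} With the usual normalization of $dd^c$,
\[
\mu=dd^cG^+\wedge dd^cG^-=(dd^cG)^2 .
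\]
This probability measure gives no mass to pluripolar sets. It is ergodic, and it has one positive and one negative Lyapunov exponent. The set $K$ is the polynomial hull of $J^*$, and hence also of $J$ (see \cite{BS1}, \cite{BS3}).

\head{B\"ottcher function} Let $V_R^+=\{|y|>\max\{|x|,R\}\}$ with $R$ large. Then $H(V_R^+)\subset V_R^+$. If $y_n$ denotes the second coordinate of $H^n(x,y)$, the B\"ottcher function is
\[
\phi(x,y)=y\prod_{n\geq0}\left(y_{n+1}/y_n^d\right)^{1/d^{n+1}}.
\]
It is holomorphic in $V_R^+$, and there
\begin{equation}\label{bottcher}
\phi\circ H=\phi^d,\qquad \log|\phi|=G^+,\qquad \phi(x,y)=y+O(1).
\end{equation}
The last estimate holds because $y_{n+1}/y_n^d=1+O(1/|y|)$, uniformly in $n$ (compare \cite{HO} and \cite[Lemma 2.2]{Pal}).

\head{Stable and unstable manifolds} There is an invariant Borel set $\mathcal{R}\subset J^*$ of full measure, whose points we call {\it regular}, with the following properties (see \cite[Sections 2 and 3]{BLS}). For $z\in\mathcal{R}$, let $W^u(z)$ be the set of points whose backward orbit approaches that of $z$ exponentially fast. Two such sets are equal or disjoint.
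\begin{itemize}
\item[(W1)] $W^u(z)$ is an injectively immersed copy of $\C$. It is tangent at $z$ to the unstable Oseledets direction $E^u(z)$, and its closure is $J^-$.
\item[(W2)] The conditional measures of $\mu$ on unstable manifolds have no atoms. Thus a subset of $\mathcal{R}$ of positive measure meets some unstable manifold in an uncountable set.
\end{itemize}
The same holds for the stable manifolds $W^s(z)$, with $E^s(z)$ and $J^+$.

\head{Pesin charts} After removing a null set from $\mathcal{R}$, there are constants $1<\lambda_1<\lambda_2$, a ball $B\subset\C^2$ and a measurable family of holomorphic embeddings
\[
\Phi_z:\{|x|,|y|<\lambda_2\}\to B,\qquad \Phi_z(0)=z\in\mathcal{R},
\]
with the following properties. The differential $D\Phi_z(0)$ maps the $x$-axis to $E^u(z)$ and the $y$-axis to $E^s(z)$. On the unit bidisc,
\begin{equation}\label{chart}
\Phi_{H(z)}^{-1}\circ H\circ\Phi_z(x,y)=\big(x\,a_z(x,y),\,y\,b_z(x,y)\big),
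\end{equation}
where $a_z$ and $b_z$ are holomorphic, $\lambda_1\leq|a_z|\leq\lambda_2$ and $|b_z|\leq1/\lambda_1$. The same holds for $H^{-1}$, with the roles of $x$ and $y$ exchanged.

These are the usual Lyapunov charts (see \cite{BP} and \cite[Section 2]{BLS}), rescaled to a fixed size and with the local invariant manifolds straightened. Indeed, in Lyapunov charts $H$ is as $C^1$-close as we wish to a hyperbolic diagonal map, and the local invariant manifolds are holomorphic graphs $y=g^u(x)$ and $x=g^s(y)$ of small slope. In the coordinates $(x-g^s(y),\,y-g^u(x))$ both axes are invariant, which gives (\ref{chart}).

Finally, for $L\in\mathbb{N}$ put
\[
\mathcal{B}_L=\{z\in\mathcal{R}:\|D\Phi_z(0)^{-1}\|>L\}.
\]
Then $\mu(\mathcal{B}_L)\to0$ as $L\to\infty$. By the ergodic theorem, we may assume that the forward and backward orbits of every regular point visit each $\mathcal{B}_L$ with frequency $\mu(\mathcal{B}_L)$.

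\section{An outline of the proof}

Magnify $\C^2$ around a regular point $z$ of $H$. At most scales, $G_H^+$ looks like a function $u(x)$ of the unstable coordinate alone, and $G_H^-$ looks like a function $v(y)$ of the stable coordinate alone. Hence $\mu_H$ looks like a product measure, supported on a product set $S(u)\times S(v)$. The function $u$ is the restriction of $G_H^+$ to an entire curve in $K_H^-$, and the B\"ottcher function shows that $S(u)$ admits no small translations (Section 4).

If the two measures in Theorem \ref{main} are not mutually singular, then at many points they have the same magnifications. So one set is a product in two systems of linear coordinates. Unless the two pairs of axes agree, this produces small translations of $S(u)$ or $S(v)$. Therefore $\sigma$ matches the invariant directions of $H$ and $F$ on a set of positive measure (Section 5). This step is an elementary relative of the Darmois--Skitovich theorem on independent linear forms. Producing a forbidden continuous symmetry by magnification is a familiar strategy in one variable; see Levin \cite{Lv} and Hochman \cite{Ho}.

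Disjoint holomorphic discs cannot all be tangent to one curve. So $\sigma$ matches some stable and unstable manifolds, and hence the escaping sets and the Green's functions (Section 6). In Section 7 we pass from Julia sets to measures. In Section 8 a second use of the B\"ottcher function gives the common iterate.

\section{Slices of the escaping set}

Let $H$ be of the form (\ref{normal}). By a {\it slice} of $G^+$ we mean a function $u=G^+\circ\psi$, where $\psi:\C\to K^-$ is a non-constant holomorphic map and $u(t)=O(|t|^N)$ at infinity for some $N$. Slices of $G^-$ are defined in the same way, with $K^+$ in place of $K^-$.

A slice $u$ is continuous, non-negative and subharmonic, and it is harmonic where it is positive. By (\ref{growth}),
\begin{equation}\label{proper}
u=\log^+\|\psi\|+O(1).
\end{equation}
Thus $u$ is not constant, and being non-negative it is not harmonic on $\C$. Let $S(u)$ be the support of $dd^cu$. This set is non-empty, and it has no isolated points because $u$ is continuous. By the minimum principle, $S(u)=\partial\{u>0\}$.

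\begin{prop}\label{discrete}
If $u$ is a slice of $G^+$ or of $G^-$, then the group
\[
\{\tau\in\C:S(u)+\tau=S(u)\}
\]
is discrete.
\end{prop}

For the unstable manifold of a saddle point, this amounts to a theorem of Cantat--Dujardin \cite[Theorem C]{CD2}, which says that $S(u)$ is not a line. Their proof goes through quasi-expansion and uniform hyperbolicity. The proof below does not use their result.

\begin{proof}
It is enough to treat $u=G^+\circ\psi$. The group is closed. If it is not discrete, it contains a real line, and after a rotation of the variable $t$ this line is $i\R$.

The components of $\{u>0\}$ are components of $\C\setminus S(u)$, so they are vertical strips or half-planes. On the boundary of each of them $u$ vanishes. Strips are excluded by the Phragm\'en--Lindel\"of principle, since $u$ has polynomial growth. A positive harmonic function on a half-plane which vanishes on the boundary is affine. Hence
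\begin{equation}\label{linear}
u(t)=a\max\{\re t-s,0\}+b\max\{s'-\re t,0\},
\end{equation}
where $s'\leq s$, and $a,b\geq0$ are not both zero. Changing $t$ to $-t$ if needed, we assume that $a>0$.

\head{The second coordinate of $\psi$} Write $\psi=(\psi_1,\psi_2)$ and take $T$ large. For $\re t>T$, the point $\psi(t)$ is far out in $K^-$, so it lies in $V_R^+$. By (\ref{bottcher}) and (\ref{linear}), the function $e^{-at}\phi(\psi(t))$ has constant modulus on this half-plane. Thus
\[
\phi(\psi(t))=\alpha e^{at}\quad\text{for }\re t>T,
\]
with $\alpha\neq0$. If $b>0$, we get in the same way $\phi(\psi(t))=\beta e^{-bt}$ for $\re t<-T$. If $b=0$, put $\beta=0$.

Consider the entire function $\psi_2(t)-\alpha e^{at}-\beta e^{-bt}$. Since $\phi=y+O(1)$, it is bounded for $\re t>T$, and also for $\re t<-T$ when $b>0$. On the rest of the plane $u$ is bounded, so all three terms are bounded by (\ref{proper}). Liouville's theorem gives
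\begin{equation}\label{exp}
\psi_2(t)=\alpha e^{at}+\beta e^{-bt}+\gamma,\qquad\alpha\neq0 .
\end{equation}

\head{The first coordinate of $\psi$} The map $H'=H_k^{-1}\circ H\circ H_k$ again has the form (\ref{normal}), and $G_H^+\circ H_k=d_kG_{H'}^+$. So $H_k^{-1}\circ\psi$ is an entire curve in $K_{H'}^-$, on which $G_{H'}^+$ equals $u/d_k$. Its second coordinate is $\psi_1$. Applying (\ref{exp}) to this curve, we see that $\psi_1$ is a linear combination of $e^{at/d_k}$, $e^{-bt/d_k}$ and $1$.

\head{Conclusion} Let $\Lambda\subset\R$ be the additive group generated by $a/d_k$ and $b/d_k$. Every polynomial in $\psi_1$ and $\psi_2$ is a finite linear combination of the functions $e^{lt}$ with $l\in\Lambda$. In particular this is true of the second coordinate of $H^{-n}\circ\psi$, for each $n\geq0$.

On the other hand, $H^{-n}\circ\psi$ is an entire curve in $K^-$, on which $G^+$ equals $u/d^n$. By (\ref{exp}), its second coordinate contains $e^{at/d^n}$ with a non-zero coefficient. Distinct exponentials are linearly independent, so $a/d^n\in\Lambda$ for all $n$. Thus the finitely generated abelian group $\Lambda$ contains a copy of $\Z[1/d]$, which is impossible.
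\end{proof}

Next we show that slices appear when $G^+$ is magnified at a regular point $z$. Put
\[
r_n=\prod_{j=0}^{n-1}|a_{H^j(z)}(0)|^{-1},\qquad\text{so that}\qquad\lambda_1\leq r_n/r_{n+1}\leq\lambda_2 .
\]
For $0<r\leq1$, let $n(r)$ be the integer $n$ with $r_{n+1}<r\leq r_n$. We say that the scale $r$ is {\it forward $L$-good} at $z$ if $H^{n(r)}(z)\notin\mathcal{B}_L$. Using $H^{-1}$, we define in the same way an integer $n'(r)$ and the {\it backward $L$-good} scales.

\begin{lem}\label{density}
If $L$ is large, then for every regular point $z$ the set of $s>0$ such that $e^{-s}$ is not forward $L$-good at $z$ has upper density less than $1/4$. The same holds for backward good scales.
\end{lem}

\begin{proof}
The part of this set in $[0,T]$ is covered by the intervals $[-\log r_n,-\log r_{n+1})$ for which $n\leq T/\log\lambda_1$ and $H^n(z)\in\mathcal{B}_L$. Each of them has length at most $\log\lambda_2$. So the upper density is at most $\mu(\mathcal{B}_L)\log\lambda_2/\log\lambda_1$.
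\end{proof}

\begin{lem}\label{zoom}
Every sequence of forward $L$-good scales $r\to0$ at $z$ has a subsequence along which
\[
d^{n(r)}\,G^+\big(\Phi_z(rx,ry)\big)\longrightarrow u(x)
\]
locally uniformly in $\C^2$, where $u$ is a slice of $G^+$. For backward $L$-good scales, $d^{n'(r)}G^-(\Phi_z(rx,ry))$ converges in the same sense to $v(y)$, where $v$ is a slice of $G^-$.
\end{lem}

\begin{proof}
We first claim that there is $\varepsilon>0$ such that, for all $n\geq0$,
\begin{equation}\label{stay}
H^n(\Phi_z(x_0,y_0))\in B\quad\text{whenever }|x_0|\leq\varepsilon r_n\text{ and }|y_0|\leq1/2 .
\end{equation}
Let $Q=\{|x|,|y|\leq1/2\}$. The functions $\log|a_w|$, for $w\in\mathcal{R}$, are pluriharmonic and uniformly bounded on the unit bidisc. So they are uniformly Lipschitz on $Q$. Let $(x_j,y_j)$ be the orbit of $(x_0,y_0)$ under the maps (\ref{chart}), and suppose that it lies in $Q$ for $j<l$, where $l\leq n$. Since $|x_j|$ increases and $|y_j|$ decreases by a factor at least $\lambda_1$ at each step,
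\[
\sum_{j<l}(|x_j|+|y_j|)\leq\frac{\lambda_1}{\lambda_1-1}.
\]
Therefore
\[
|x_l|=|x_0|\prod_{j<l}|a_{H^j(z)}(x_j,y_j)|\leq C_1|x_0|/r_l\leq C_1\varepsilon,
\]
with a uniform constant $C_1\geq1$. If $\varepsilon=1/(2C_1)$, then $(x_l,y_l)\in Q$, and (\ref{stay}) follows by induction.

Now put $n=n(r)$ and $\Psi_r(x,y)=H^n(\Phi_z(rx,y))$. Let $0\leq i\leq n$, $|x|\leq\varepsilon\lambda_1^i$ and $|y|\leq1/2$. Then $|rx|\leq\varepsilon r_{n-i}$, so (\ref{stay}) gives
\begin{equation}\label{bound}
\Psi_r(x,y)\in H^i(B).
\end{equation}
By Montel's theorem, a subsequence of $\Psi_r$ converges locally uniformly on $\C\times\{|y|<1/2\}$ to a map $\Psi$. Put $\psi(x)=\Psi(x,0)$ and $u=G^+\circ\psi$. Then
\[
d^nG^+(\Phi_z(rx,ry))=G^+(\Psi_r(x,ry))\longrightarrow u(x)
\]
locally uniformly in $\C^2$.

It remains to check that $u$ is a slice. We have $G^-\circ\Psi_r\leq d^{-n}\sup_BG^-$, so $\psi$ takes its values in $K^-$. By (\ref{bound}), $u\leq d^i\sup_BG^+$ on the disc of radius $\varepsilon\lambda_1^i$, so $u$ has polynomial growth. Finally, since $r$ is good, (\ref{chart}) gives
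\[
\left\|\frac{\partial\Psi_r}{\partial x}(0,0)\right\|\geq\frac{r}{Lr_n}\geq\frac{1}{L\lambda_2},
\]
so $\psi$ is not constant. The statement for $G^-$ follows by symmetry.
\end{proof}

\section{Relation between the invariant directions of $H$ and $F$}

In this section and the next, $H$ and $F$ both have the form (\ref{normal}), and $\sigma$ is as in Theorem \ref{main}.

\begin{prop}\label{directions}
There is a set $X$ with $\mu_H(X)>0$ such that, for every $z\in X$, the point $z$ is regular for $H$, the point $\sigma(z)$ is regular for $F$, and $D\sigma(z)$ maps the unordered pair $\{E_H^u(z),E_H^s(z)\}$ onto $\{E_F^u(\sigma(z)),E_F^s(\sigma(z))\}$.
\end{prop}

\begin{proof}
Let $\nu=\sigma^*\mu_F$, and let $\rho$ be the density of the part of $\nu$ which is absolutely continuous with respect to $\mu_H$. By hypothesis, the set $\{\rho>0\}$ has positive $\mu_H$-measure. On this set $\mu_H$ is absolutely continuous with respect to $\nu$. So $\mu_H$-almost every $z$ in it is regular for $H$, and has an image $\sigma(z)$ which is regular for $F$. By the Lebesgue--Besicovitch differentiation theorem, $\mu_H$-almost every $z$ also satisfies
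\begin{equation}\label{lebesgue}
\lim_{r\to0}\frac{|\nu-\rho(z)\mu_H|(B(z,r))}{\mu_H(B(z,r))}=0,
\end{equation}
where $B(z,r)$ is the Euclidean ball. Let $X$ be the set of points with $0<\rho(z)<\infty$ which have these properties, and fix $z\in X$.

\head{Magnifying the two measures} Let $\Phi$ be the chart of $H$ at $z$ and $\widetilde\Phi$ the chart of $F$ at $\sigma(z)$. Let $M$ be the differential at $0$ of $\widetilde\Phi^{-1}\circ\sigma\circ\Phi$. We must show that $M$ preserves or exchanges the coordinate axes.

Four sets of upper density less than $1/4$ cannot cover a half-line. So by Lemma \ref{density}, for large $L$ there is a sequence of scales $r\to0$ which are forward and backward $L$-good, both for $H$ at $z$ and for $F$ at $\sigma(z)$. Pass to a subsequence for which Lemma \ref{zoom} applies in all four cases. We obtain slices $u,v$ of $G_H^+,G_H^-$ and slices $\tilde u,\tilde v$ of $G_F^+,G_F^-$. The product measures
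\[
\omega=dd^cu(x)\wedge dd^cv(y),\qquad\tilde\omega=dd^c\tilde u(x)\wedge dd^c\tilde v(y)
\]
are non-zero, and their supports are $S(u)\times S(v)$ and $S(\tilde u)\times S(\tilde v)$.

Put $\eta_r(\zeta)=\Phi(r\zeta)$. Wedge products are continuous under locally uniform convergence of the potentials (\cite{BT}). Hence there are constants $c_r>0$ such that
\begin{equation}\label{limitH}
c_r\,\eta_r^*\mu_H\longrightarrow\omega
\end{equation}
weakly on $\C^2$. Further, $\sigma(\eta_r(\zeta))=\widetilde\Phi(rM_r(\zeta))$, where $M_r\to M$ locally uniformly. So there are constants $\tilde c_r>0$ such that
\begin{equation}\label{limitF}
\tilde c_r\,\eta_r^*\nu\longrightarrow M^*\tilde\omega .
\end{equation}

Given a compact set $E\subset\C^2$, there are a constant $C$ and a compact set $E'$ such that $\eta_r(E)\subset B(z,Cr)\subset\eta_r(E')$ for small $r$. By (\ref{limitH}), the numbers $c_r\mu_H(B(z,Cr))$ are bounded. So by (\ref{lebesgue}) the total variation of $c_r\eta_r^*(\nu-\rho(z)\mu_H)$ on $E$ tends to $0$. Therefore
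\[
c_r\,\eta_r^*\nu\longrightarrow\rho(z)\,\omega .
\]
This limit and the limit in (\ref{limitF}) are both non-zero, so they are proportional. In particular they have the same support:
\begin{equation}\label{product}
M\big(S(u)\times S(v)\big)=S(\tilde u)\times S(\tilde v).
\end{equation}

\head{Comparing the two product structures} Let $\Sigma=S(u)\times S(v)$, and consider the projection
\[
P=M^{-1}\begin{pmatrix}1&0\\0&0\end{pmatrix}M=\begin{pmatrix}p_{11}&p_{12}\\p_{21}&p_{22}\end{pmatrix}.
\]
Let $\zeta,\zeta'\in\Sigma$. By (\ref{product}), the point with the first coordinate of $M\zeta$ and the second coordinate of $M\zeta'$ lies in $M(\Sigma)$. In other words,
\[
\zeta'+P(\zeta-\zeta')\in\Sigma .
\]
Take $\zeta=(x,y)$ and $\zeta'=(x,y')$, and look at the first coordinate. We get
\[
x+p_{12}(y-y')\in S(u)\quad\text{for all }x\in S(u)\text{ and }y,y'\in S(v).
\]
Since $y$ and $y'$ can be exchanged, $S(u)+p_{12}(y-y')=S(u)$. The set $S(v)$ has no isolated points, so $y-y'$ can be non-zero and arbitrarily small. Proposition \ref{discrete} forces $p_{12}=0$. Exchanging the roles of $u$ and $v$ gives $p_{21}=0$.

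Thus $P$ is a diagonal projection of rank one, and its image and kernel are the two coordinate axes. By the definition of $P$, they are also the preimages of the two axes under $M$.
\end{proof}

\section{Relation between $G_H^\pm$ and $G_F^\pm$}

We now pass from directions to manifolds. The argument is that of \cite[Lemma 6.4]{BLS} and \cite[Lemma 11.3]{CD3}, which is also used in \cite{Du}. We give the details, since we only have tangency on a set of positive measure.

\begin{lem}\label{manifolds}
Either $\sigma(J_H^+)=J_F^+$ and $\sigma(J_H^-)=J_F^-$, or $\sigma(J_H^+)=J_F^-$ and $\sigma(J_H^-)=J_F^+$.
\end{lem}

\begin{proof}
Replacing $X$ by a subset of positive measure, we may assume that $D\sigma$ matches the directions in the same order at all points of $X$. Suppose that it maps $E_H^u$ to $E_F^u$. We show that $\sigma(J_H^-)=J_F^-$. The proof is the same for the stable directions, and for the other order.

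By (W2), some unstable manifold $W$ of $H$ contains uncountably many points of $X$. So there is a coordinate bidisc $\{|x|,|y|<1\}$ in which the disc $\{y=0\}$ is a piece of $\sigma(W)$ containing uncountably many points $(\xi,0)$ of $\sigma(X)$. At each of them, the unstable manifold of $F$ is tangent to $\{y=0\}$. Hence a piece of it is the graph of a holomorphic function $g_\xi$ on a disc centred at $\xi$, with
\[
|g_\xi|<1,\qquad g_\xi(\xi)=g_\xi'(\xi)=0 .
\]
For some $\varepsilon>0$, uncountably many of these discs have radius at least $2\varepsilon$. An uncountable subset of $\C$ contains one of its accumulation points. After a translation, we may therefore assume that the centres of these discs include $0$ and a sequence $\xi_j\to0$ with $\xi_j\neq0$.

Suppose that $g_0\not\equiv0$. For large $j$, the function $h_j=g_0-g_{\xi_j}$ is defined on $\{|x|<\varepsilon\}$, and $h_j(\xi_j)=g_0(\xi_j)\neq0$. Two of our graphs which meet at a point are open pieces of one injectively immersed curve, so they agree near that point. It follows that $h_j$ has no zeros. Harnack's inequality for the positive harmonic function $\log(2/|h_j|)$ now gives
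\[
\left|\frac{g_0'(\xi_j)}{g_0(\xi_j)}\right|=\left|\frac{h_j'(\xi_j)}{h_j(\xi_j)}\right|\leq\frac4\varepsilon\log\frac{2}{|h_j(\xi_j)|}=\frac4\varepsilon\log\frac{2}{|g_0(\xi_j)|}.
\]
As $g_0$ has a zero of finite order at $0$, the left side is comparable to $1/|\xi_j|$, while the right side is $O(\log(1/|\xi_j|))$. This is absurd. Thus $g_0\equiv0$, and $\sigma(W)$ shares a disc with an unstable manifold $W'$ of $F$.

We claim that $\sigma(W)=W'$. The germs of smooth complex curves in $\C^2$, with the sheaf topology, form a Hausdorff space whose components are Riemann surfaces. They are not compact, since they map non-trivially to $\C^2$. By (W1), $\sigma(W)$ and $W'$ give two open subsets, each biholomorphic to $\C$, of one component $Y$. The universal cover of $Y$ is then $\C$. An injective holomorphic map $\C\to Y$ lifts to an injective entire function, which is affine, so the map is onto. Hence both open subsets equal $Y$, which proves the claim.

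Taking closures and using (W1), we get $\sigma(J_H^-)=J_F^-$.
\end{proof}

\begin{prop}\label{green}
There are constants $c^+,c^->0$ such that either $G_F^\pm\circ\sigma=c^\pm G_H^\pm$ for both signs, or $G_F^\mp\circ\sigma=c^\pm G_H^\pm$ for both signs. Moreover, $\sigma$ is a polynomial automorphism.
\end{prop}

\begin{proof}
Suppose for instance that $\sigma(J_H^+)=J_F^+$. The non-zero positive closed current $dd^c(G_F^+\circ\sigma)$ is supported in $J_H^+$. By (U), there are $c^+>0$ and an entire function $g$ such that
\[
G_F^+\circ\sigma-c^+G_H^+=\re g .
\]
The left side vanishes on $J_H^+$. So $g$ is constant on a stable manifold, and hence on $J_H^+$ by (W1). This set carries $\mu_H$, so it is not pluripolar. Thus $g$ is constant and $\re g=0$. The other identities are proved in the same way.

By (\ref{growth}), these identities show that $\sigma$ and $\sigma^{-1}$ have polynomial growth. So they are polynomial maps.
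\end{proof}

\section{Relation between $\mu_H$ and $\mu_F$}

The next lemma shows that the null sets of the equilibrium measure are determined locally by the filled Julia set. We use the following consequence of Demailly's inequality for the maximum of two functions (see \cite[Chapter 3]{GZ}). If $w\leq w'$ are locally bounded plurisubharmonic functions, then
\begin{equation}\label{contact}
(dd^cw)^2\leq(dd^cw')^2\quad\text{on the set }\{w=w'\}.
\end{equation}

\begin{lem}\label{class}
Let $G_1$ and $G_2$ be continuous non-negative plurisubharmonic functions on an open set $O\subset\C^2$, with the same zero set $Z$. Suppose that $(dd^cG_1)^2$ and $(dd^cG_2)^2$ vanish outside $Z$. Then these two measures have the same null sets.
\end{lem}

\begin{proof}
We work in a ball $O'$ which is relatively compact in $O$. For $j\geq1$, let $w_j$ be the largest plurisubharmonic function on $O'$ below the continuous function $\min\{G_1,jG_2\}$. Then $0\leq w_j\leq w_{j+1}\leq G_1$.

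Given $\varepsilon>0$, the function $G_2$ has a positive lower bound on $O'\cap\{G_1\geq\varepsilon\}$. So $\max\{G_1-\varepsilon,0\}\leq w_j$ for large $j$. Hence $w_j\to G_1$ uniformly, and $(dd^cw_j)^2\to(dd^cG_1)^2$ weakly.

By balayage (\cite{BT}), $(dd^cw_j)^2$ vanishes on the open set where $w_j<\min\{G_1,jG_2\}$. By (\ref{contact}), it is at most $(dd^cG_1)^2$ on $\{w_j=G_1\}$, and at most $j^2(dd^cG_2)^2$ on $\{w_j=jG_2\}$. So it is carried by $Z$. All our functions vanish on $Z$, and (\ref{contact}) gives
\[
(dd^cw_j)^2\leq(dd^cw_{j+1})^2,\qquad(dd^cw_j)^2\leq j^2(dd^cG_2)^2 .
\]
Thus $(dd^cG_1)^2$ is an increasing limit of measures which are absolutely continuous with respect to $(dd^cG_2)^2$. So it is itself absolutely continuous. The converse follows by symmetry.
\end{proof}

\section{Proofs of Theorem \ref{main}, Theorem \ref{main2} and Corollary \ref{cor}}

Let $H$ be of the form (\ref{normal}). Let $\Gamma_H$ be the group of holomorphic automorphisms $A$ of $\C^2$ for which $G^+\circ A$ is a positive multiple of $G^+$ and $G^-\circ A$ is a positive multiple of $G^-$. The following lemma is known (see \cite{La}, \cite{BPV}). We include a short proof with the B\"ottcher function, in the spirit of \cite{Pal}.

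\begin{lem}\label{group}
The iterates of $H$ have finite index in $\Gamma_H$.
\end{lem}

\begin{proof}
For $A\in\Gamma_H$, write $G^+\circ A=\chi(A)G^+$. Since $A^*\mu$ has mass one, $G^-\circ A=\chi(A)^{-1}G^-$. By (\ref{growth}), $A$ is a polynomial map of degree at most $\max\{\chi(A),\chi(A)^{-1}\}$.

Suppose that $1/2<\chi(A)<2$. Then $A$ is affine. It preserves $K^+$ and $K^-$, so it fixes $[1:0:0]$ and $[0:1:0]$. Thus
\begin{equation}\label{affine}
A(x,y)=(ax+b,\ \alpha y+\beta).
\end{equation}
Both $G^+(0,y)$ and $G^+(A(0,y))$ equal $\log|y|+O(1)$ as $y\to\infty$, so $\chi(A)=1$. Hence $\chi(\Gamma_H)$ is a discrete subgroup of $\R_{>0}$ containing $\chi(H)=d$. It remains to show that $N=\ker\chi$ is finite.

The group $N$ is a closed group of maps of the form (\ref{affine}). It preserves the compact set $\{G\leq1\}$, which has interior points. So it is a compact solvable Lie group, and its identity component $N_0$ is a torus. Conjugation by $H$ is a continuous automorphism of $N$, and hence of $N_0$.

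For $A\in N$ we have $|\phi\circ A|=|\phi|$ near $[0:1:0]$. So $(\phi\circ A)/\phi$ is constant there, and by (\ref{bottcher}) the constant is the coefficient $\alpha=\alpha(A)$ in (\ref{affine}). From $\phi\circ H=\phi^d$ we get
\[
\alpha(H\circ A\circ H^{-1})=\alpha(A)^d .
\]
Thus the character $\alpha$ of $N_0$ is a $d^n$-th power for every $n$. The character group of a torus is free abelian of finite rank, so $\alpha=1$ on $N_0$. The same argument for $H^{-1}$ shows that $a=1$ on $N_0$. Hence $N_0$ is a compact group of translations. It is therefore trivial, and $N$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may conjugate $H$ and $F$ separately by polynomial automorphisms, if we change $\sigma$ accordingly. So we may assume that both have the form (\ref{normal}). By Proposition \ref{green}, $\sigma$ is a polynomial automorphism, and in both cases of that proposition $\sigma^{-1}\circ F\circ\sigma$ belongs to $\Gamma_H$. By Lemma \ref{group},
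\[
\sigma^{-1}\circ F^m\circ\sigma=H^n
\]
for some $m\geq1$ and $n\in\Z$. Since $F$ has infinite order, $n\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Clearly (g) implies all the other statements, (d) implies (b), and (c) implies (e). The polynomial hull of a compact set is also its hull with respect to entire functions, so it is respected by all holomorphic automorphisms of $\C^2$. In particular, $K$ is the hull of $J$ and of $J^*$ for every loxodromic automorphism, whether or not it has the form (\ref{normal}). Hence each of (a) and (b) implies (c).

Transport the function (\ref{growth}) from a normal form of $H$. This gives a continuous non-negative plurisubharmonic function $G_H$ with zero set $K_H$ and with $(dd^cG_H)^2=\mu_H$. Define $G_F$ in the same way. If (e) holds, Lemma \ref{class} shows that $\mu_H$ and $\mu_F$ have the same null sets in $O$. Since $\mu_H(O)>0$, we get (f). Finally, (f) implies (g) by Theorem \ref{main}.
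\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\sigma(J_H)=J_F$, then taking hulls gives $\sigma(K_H)=K_F$. By Lemma \ref{class}, applied to $G_H$ and $G_F\circ\sigma$, the measures $\mu_H$ and $\sigma^*\mu_F$ have the same null sets. So Theorem \ref{main} applies.

For the second assertion, take $F=H$ of the form (\ref{normal}). By Proposition \ref{green}, an automorphism which preserves $J_H$ either preserves or exchanges $G^+$ and $G^-$, up to positive factors. So $\Gamma_H$ has index at most two in the group of these automorphisms, and Lemma \ref{group} completes the proof.
\end{proof}

Statement (e) of Theorem \ref{main2} is local, but it concerns the filled Julia set. Our passage from $J^*$ to $K$ uses polynomial hulls, which cannot be computed locally.

\head{Question} Suppose that $J_H^*\cap O=J_F^*\cap O\neq\emptyset$ for some open set $O$. Do $H$ and $F$ have a common iterate?

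\end{document}
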